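\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Gap}{\operatorname{Gap}}
\newcommand{\Over}{\operatorname{Over}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On the maximum load of heavily loaded two-choice allocation on graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the process in which $m$ balls are placed one by one on the less loaded endpoint of a random edge of a $d$-regular graph with $n$ vertices. We give a condition on a finite initial period of the process that guarantees a small maximum load for every $m$, and we verify it for two classes of graphs. When $d$ is polynomial in $n$, the maximum load is at most $m/n+\log_2\log n+O(1)$ with high probability, as on the complete graph, whenever the spectral gap is at least $d^{-1/2+\alpha}$ for a fixed $\alpha>0$. This extends the theorem of Kenthapadi and Panigrahy from $m=n$ to all $m$, answering a question of Peres, Talwar and Wieder. On vertex-transitive graphs the spectral gap may be much smaller. In particular, on the hypercube the loads differ by $O(\log n)$ and exceed their average by $O(\log n/\log\log n)$, and both orders are optimal. The proofs bound the variance of a martingale by the decrease of the disagreement in a randomized averaging system.
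\end{abstract}

\section{Introduction}\label{sec:intro}

Sending each task to the less loaded of two random servers is a simple and very effective way of balancing a load. If $m$ balls are placed in $n$ bins by this greedy rule, the fullest bin exceeds the average by only $\log_2\log n+O(1)$. This was proved for $m=n$ in~\cite{ABKU} and for all $m$ in~\cite{BCSV}. In a network, however, the two candidate servers have to be neighbors, so that each ball is offered the endpoints of a random edge of a $d$-regular graph. We call the difference between the maximum and the average load the \emph{overload}, and the difference between the maximum and the minimum load the \emph{gap}. We want to know on which graphs these two quantities remain as small as on the complete graph, however many balls are placed.

For $m=n$ the degree decides. Kenthapadi and Panigrahy~\cite{KP} bounded the overload by $\log_2\log n+O(\log n/\log(d/\log^4n))$, and gave a lower bound of order $\log\log n+\log n/\log(d\log n)$. For large $m$ the degree is not enough, because imbalances accumulate across sparse cuts. Peres, Talwar and Wieder~\cite{PTW} proved that the gap is $O(\beta^{-1}\log n)$ for all $m$, where $\beta$ is the edge expansion. They left open whether the much smaller overload of~\cite{KP} persists on dense graphs when $m$ is large. Los and Sauerwald~\cite{LS} obtained sublogarithmic bounds on very strong expanders, which reach $O(\log\log n)$ when all nontrivial eigenvalues of the random walk are polynomially small.

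Less is known without expansion. The gap is at least of order $\log n$ on every regular graph, and Peres has conjectured that it agrees with the range of the Gaussian free field up to a logarithmic factor; see~\cite{BF}. Olesker-Taylor, Sauerwald and Zanetti showed that in equilibrium the expected load difference across a random edge is at most two (see the account in~\cite{Oke}), and Okechukwu~\cite{Oke} proved lower bounds on cycles and tori. Small gaps on poor expanders have been obtained for other strategies~\cite{BF,Oke2}, and for a linear process in which the two endpoints average their loads~\cite{Kra}.

In this paper we obtain, for every $m$, a gap of order $\log n$ and an overload of the order found in~\cite{KP}. Writing $\lambda_1$ for the spectral gap, the results apply to
\begin{enumerate}[i)]
\item vertex-transitive graphs on which the free field, after a few steps of local averaging, has small variance; these include the hypercube and many graphs with polynomially small $\lambda_1$; and
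\item all regular graphs for which $\lambda_1\sqrt d$ exceeds a fixed power of $\log n$.
\end{enumerate}
To the best of our knowledge, the doubly logarithmic bound was not known for large $m$ even on dense graphs with $\lambda_1$ bounded below by a constant. Our results require a degree that grows with $n$, and say nothing about graphs of bounded degree.

The guiding idea comes from the analysis of randomized consensus by Frasca and Hendrickx~\cite{FH}. They charge each increase of the variance of a martingale to a decrease of the disagreement between the nodes. The resulting sum telescopes, and so the bound does not depend on how long the system takes to converge. Greedy allocation is nonlinear, but its response to one extra ball is a product of averaging matrices, as discovered by Okechukwu~\cite{Oke}. We apply the argument of~\cite{FH} to this product, with a concave function of the disagreement in place of the disagreement itself. The main difficulty is that the matrices depend on the loads: they average well only if the loads are already balanced. We also use the exponential potential of~\cite{PTW} and a version of the layered induction of~\cite{ABKU}. Other borrowed ideas are credited where they appear.

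\subsection*{Notation and preliminaries}
The graph $G$ is connected, simple and $d$-regular, with vertex set $I$ of size $n$, and $\ell=\log n$. The transition matrix of its simple random walk is $P$, and $0=\lambda_0<\lambda_1\le\dots\le\lambda_{n-1}\le2$ are the eigenvalues of $\mathrm{Id}-P$. We write $\ip{f}{f'}=\sum_vf(v)f'(v)$, and a bar denotes the mean of the entries of a vector.

We consider families of graphs with $n\to\infty$, and take $n$ large. A quantity is \emph{negligible} if it is $O(n^{-b})$ for every $b$, uniformly in the vertices, times and other indices involved. The constants $c,C>0$ depend only on the parameters $j$ and $A$ of Theorem~\ref{th:main}. We make no attempt to optimize powers of $\ell$.

We use three standard inequalities.
\begin{itemize}
\item Freedman's inequality~\cite{Fre}, in continuous time. If a martingale has jumps at most $b$, then the probability that it deviates by $x$ while its predictable quadratic variation is at most $y$ is at most $2e^{-x^2/(2y+2bx)}$.
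\item The convexity inequality~\cite{BDG}. For $q\ge1$, a filtration $(\cF_s)$ and nonnegative $X_s$, not necessarily adapted, $\|\int\E[X_s|\cF_s]ds\|_{L^q}\le q\|\int X_sds\|_{L^q}$.
\item The Dvoretzky--Kiefer--Wolfowitz inequality~\cite{Mas}. The empirical distribution function of $d$ i.i.d.\ variables is uniformly within $x$ of its mean, except with probability $2e^{-2dx^2}$.
\end{itemize}

\section{Problem statement and main result}\label{sec:main}

A \emph{request} is an ordered pair $\omega=(u,v)$ of adjacent vertices, and $\Omega$ is the set of the $nd$ requests. Given loads $h\in\Z^I$, the \emph{owner} $o_h(\omega)$ is $u$ if $h(u)\le h(v)$, and $v$ otherwise. We denote by $h^\omega$ the result of adding one ball at the owner. The greedy process is
\[
H_{m}=(H_{m-1})^{\omega_{m}},
\]
where the $\omega_m$ are independent and uniform on $\Omega$, and $H_0=0$ unless otherwise stated. Thus the edge is uniform and ties are broken fairly. Observe that $h\le h'$ implies $h^\omega\le(h')^\omega$. We are interested in
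\[
\Gap(h)=\max h-\min h,\qquad \Over(h)=\max h-\bar h.
\]

Let $h_t$ be the same process in continuous time, where each request arrives at rate $1/d$. Let $\cL$ be its generator and $\cF_t$ the history of the requests. Balls arrive at total rate $n$, and vertex $v$ receives them at rate
\[
r_h(v)=P\1_{\{h\ge h(v)\}}(v)+P\1_{\{h>h(v)\}}(v)\le2.
\]
A level set $S=\{h\ge k\}$ receives a ball only if both endpoints of the request are in $S$, so that
\begin{equation}\label{eq:rate}
\sum_{v\in S}r_h(v)=\ip{\1_S}{P\1_S}=|S|-\ip{\1_S}{P\1_{S^c}}.
\end{equation}

Fix an integer $j\ge1$. We put $T=\lceil\ell^{16}/\lambda_1\rceil$, and assume that a tolerance $\eps=\eps(G)$ is given with
\begin{equation}\label{eq:standing}
1/n\le\eps\le\ell^{-20},\qquad T\le\eps n,\qquad d^{\,j}\ge1/\eps.
\end{equation}
Let $S_k(t)=\{h_t\ge k\}$ and $s_k(t)=\E|S_k(t)|/n$. Define
\[
\sigma=\inf\big\{t:\ |P^j\1_{S_k(t)}(v)-s_k(t)|>\eps\text{ for some }v\in I,\ k\in\Z\big\}.
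\]
Before time $\sigma$, every vertex sees nearly the same distribution of loads after $j$ steps of the walk. All our bounds follow from the next result.

\begin{theorem}[Homogeneity condition]\label{th:main}
Assume~\eqref{eq:standing} and that $\Prob(\sigma\le T)$ is negligible. For every integer $A\ge1$ there is $C$ such that, for $n$ large and for every $m\ge0$, with probability at least $1-n^{-A}$,
\begin{equation}\label{eq:main}
\Gap(H_m)\le C\log n,\qquad
\Over(H_m)\le\frac{\log\log n}{\log(1+1/j)}+C\,\frac{\log n}{\log(1/\eps)}.
\end{equation}
\end{theorem}

The spectral gap appears only in the horizon $T$ of the hypothesis, and not in the conclusion. For $j=1$ and polynomially small $\eps$, the overload is at most $\log_2\log n+O(1)$. The proof needs five lemmas, of which the first is a form of the potential estimate of~\cite{PTW}.

\begin{lemma}[Potential]\label{lem:pot}
Let $0<\beta\le1$, $a=\beta/12$ and $\Phi(h)=\sum_v\cosh(a(h(v)-\bar h))$. If $\ip{\1_S}{P\1_{S^c}}\ge\beta\min(|S|,|S^c|)$ for every level set $S$ of $h$, then
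\[
\cL\Phi(h)\le-a^2\Phi(h)+4a^2n.
\]
\end{lemma}
\begin{proof}
Let $x=a(h-\bar h)$. A ball at $w$ changes $x_v$ by $a(\1_{\{v=w\}}-1/n)$. Since $e^y\le1+y+y^2$ for $|y|\le1$,
\[
\cL\Phi\le a\sum_v(r_h(v)-1)\sinh x_v+3a^2\Phi.
\]
Decomposing $\sinh x$ into level sets and using~\eqref{eq:rate}, we find that the sum is at most $-\beta D$, where $D=\sum_v|\sinh x_v-\sinh\mu|$ and $\mu$ is a median of $x$.

Suppose that $\mu>0$. Since $\sum_vx_v=0$, the negative entries of $x$ have total at most $-n\mu/2$, and their number $N$ is at most $n/2$. By convexity, $D\ge N\sinh(n\mu/(2N))\ge\frac n2\sinh\mu$. The case $\mu<0$ is symmetric. In all cases $\Phi\le n+\sum_v|\sinh x_v|\le n+3D$, and hence $\cL\Phi\le-4a^2(\Phi-n)+3a^2\Phi$.
\end{proof}

Unless otherwise stated, we take $\beta=1/(3j)$ in the definitions of $a$ and $\Phi$. Note that $T\le\eps n$ implies
\begin{equation}\label{eq:count}
\sup_{t\le T}|\bar h_t-t|\le1\quad\text{outside an event of negligible probability.}
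\end{equation}

\begin{lemma}[Loads before $\sigma$]\label{lem:before}
\begin{enumerate}[(i)]
\item We have $\E[\Phi(h_t);\sigma>t]\le4n$ for all $t$. The probability that $\Phi(h_t)\ge x$ for some $t\le T$ with $t<\sigma$ is at most $n(1+T)/x$.
\item There is $K=K(j)$ with the following property. Let $t_0\le T$ and $\Prob(\sigma>t_0)\ge1/2$. Outside an event of negligible probability, $\sigma>t_0$ implies that for all $t\le t_0$,
\[
\max_v|h_t(v)-t|\le\ell^2,\qquad\max_v\big(P^j|h_t-t|\big)(v)\le K.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Before $\sigma$, averaging over $v$ shows that $P^j\1_S$ is everywhere within $2\eps$ of $|S|/n$, for each level set $S$. If $U$ is the smaller of $S$ and $S^c$, then
\[
|U|/3\le\ip{\1_U}{P^j\1_{U^c}}\le j\ip{\1_U}{P\1_{U^c}},
\]
because a stationary walk that leaves $U$ must do so at one of its $j$ steps. So Lemma~\ref{lem:pot} applies before $\sigma$. Claim (i) follows by optional stopping, applied to $e^{a^2t}\Phi(h_t)$ and to $\Phi(h_t)$.

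The first bound in (ii) follows from (i) and~\eqref{eq:count}. For the second, let $\psi_t(y)=\min(|y-t|,\ell^2)$. On $\Z$, this function is a constant plus a combination of the indicators $\1_{\{y\ge k\}}$, with coefficients of total absolute value at most $2\ell^2$. Hence, on $\{\sigma>t\}$, every entry of $P^j\psi_t(h_t)$ is within $2\ell^2\eps\le1$ of a deterministic number $c_t$. Averaging over $v$ and taking expectations gives, for $t\le t_0$,
\[
\frac{c_t-1}2\le\E\Big[\frac1n\sum_v|h_t(v)-t|;\ \sigma>t\Big]\le\frac4a+\E|\bar h_t-t|\le\frac4a+1.
\]
Finally, $\psi_t(h_t)=|h_t-t|$ when the first bound holds.
\end{proof}

Let $\tau=\ell^7$, and call the intervals $[i\tau,(i+1)\tau]$, $i\ge0$, \emph{windows}. A window is \emph{mixing} if the following two properties hold in it. First, each vertex receives at most $3\tau$ balls. Second, for each $v$ and any two neighbors $u,u'$ of $v$, possibly equal, $v$ receives a ball at a moment when its load is strictly smaller than those of $u$ and $u'$.

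\begin{lemma}[Mixing windows]\label{lem:windows}
Let $t_0\le T$ and $\Prob(\sigma>t_0)\ge1/2$. Let $h'_t$ be driven by the same requests as $h_t$, starting from a fixed vector in $\{0,1\}^I$. Outside an event of negligible probability, $\sigma>t_0$ implies that all windows contained in $[0,t_0]$ are mixing for $h'$.
\end{lemma}
\begin{proof}
Write $z=h'_t-t$, and call $t$ \emph{regular} if $\max|z|\le2\ell^2$ and $\max P^j|z|\le K+1$. We have $h_t\le h'_t\le h_t+1$. By Lemma~\ref{lem:before}(ii), it suffices to prove that a given window $J$ has negligible probability of being regular throughout without being mixing. The bound $3\tau$ fails with negligible probability, since $r_h\le2$. We fix $v,u,u'$, and denote by $\zeta$ the first time in $J$ that is not regular.

We first bound time averages. We have $r_{h'}(w)-1=\frac1d\sum_{w'\sim w}\operatorname{sgn}(z_{w'}-z_w)$, and $z_w\operatorname{sgn}(z_{w'}-z_w)\le-|z_w|+2|z_{w'}|$. Thus $z_w^2$ has drift at most $-2|z_w|+4(P|z|)(w)+2$. Up to time $\zeta$, its martingale part has jumps $O(\ell^2)$ and quadratic variation $O(\ell^4\tau)$ on $J$. By Freedman's inequality, it exceeds $\tau$ with negligible probability. So, if $J$ is regular throughout, we may assume that
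\[
\int_J|z_w|\,dt\le2\int_J(P|z|)(w)\,dt+2\tau\qquad\text{for all }w.
\]
Applying $P^i$ and descending from $i=j-1$ gives $\int_J(P^i|z|)(w)\,dt\le C\tau$ for all $w$ and all $i\le j$. Call a time \emph{favorable} if
\[
|z_v|+\sum_{i<j}\big((P^i|z|)(u)+(P^i|z|)(u')\big)\le K'.
\]
For a large enough constant $K'$, the favorable times in $J$ then have measure at least $\tau/2$.

Next, let $s$ be a favorable stopping time, and let $R$ be a large constant. Condition on $\cF_s$ and on the event, of probability $e^{-2R}$, that no request involves $v$ during $(s,s+R]$. Put
\[
y=h'_s(v)+1,\qquad x_w=(y-h'_t(w))_+,\qquad b_w=\1_{\{h'_t(w)<y\}}.
\]
If $w\ne v$, each request $(w,w')$ with $b_w=1$ and $b_{w'}=0$ lowers $x_w$ by one, and none of these requests involves $v$. Therefore every $x_w$ decreases at rate at least $b_w-Pb(w)-\1_{\{w=v\}}$. The sum $X=\sum_{i<j}P^ix(u)$ then decreases at rate at least $b_u-P^jb(u)-j/d$. At time $s$ we have $X\le C$, and at a regular time $t>s+K'$ we have $P^jb(u)\le(K+1)/(t-s-K')$. Since $X\ge0$, the conditional expectation of $\int_s^{(s+R)\wedge\zeta}b_u\,dt$ is at most $C\log R+jR/d$.

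The function $b_u$ is nonincreasing in time, and $d\to\infty$ by~\eqref{eq:standing}. Hence, for $R$ large, the conditional probability that $\zeta>s+R$ and $b_u=1$ at time $s+R$ is at most $1/4$. The same holds for $u'$. Thus, with probability at least $e^{-2R}/2$ given $\cF_s$, either $\zeta\le s+R$ or $v$ is strictly below $u$ and $u'$ at time $s+R$.

We repeat this trial, each time from the first favorable time after the end of the previous trial. If $J$ is regular throughout, at least $\tau/(3R)$ trials end more than $5\ell^2$ before the end of $J$. That the first $\lfloor\tau/(3R)\rfloor$ trials all fail has probability at most $e^{-c\tau}$. After a success, $v$ stays below $u$ and $u'$ until it receives a ball, and regularity forces this to happen within time $5\ell^2$. A union bound over $v,u,u'$ and the windows concludes the proof.
\end{proof}

We now come to the averaging system. Let $\Omega_i$ be the set of requests that are owned, under $H_{i-1}$, by the vertex receiving the $i$-th ball. Let $\Pi_i$ be the matrix that replaces the entries of $g\in\R^\Omega$ on $\Omega_i$ by their mean. We put
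\[
\|g\|^2=\frac1d\sum_\omega g(\omega)^2,\qquad V(g)=\|g-\bar g\|^2,
\]
and call $V(g)$ the \emph{disagreement} of $g$. Each $\Pi_i$ is a doubly stochastic orthogonal projection, and so does not increase $V$. The next lemma is a variant of the representation in~\cite[Section~3]{Oke}.

\begin{lemma}[Response to one ball]\label{lem:response}
Let $H_0$ be arbitrary, and drive a second process from $(H_0)^\omega$ with the same requests. After $i$ steps it equals $(H_i)^{\xi_i}$, where, conditionally on the load path $(H_i)_{i\ge0}$, the sequence $(\xi_i)$ is a Markov chain on $\Omega$ started at $\omega$, with transition matrices $\Pi_1,\Pi_2,\dots$
\end{lemma}
\begin{proof}
Given the load path, the $\omega_i$ are independent and uniform on the sets $\Omega_i$. Raising the load of a vertex does not change the owner of a request that this vertex does not own. So, if $\xi_{i-1}\notin\Omega_i$, the requests $\xi_{i-1}$ and $\omega_i$ do not affect each other, and we take $\xi_i=\xi_{i-1}$. If $\xi_{i-1}\in\Omega_i$, the second process equals $H_i$ before step $i$, and we take $\xi_i=\omega_i$.
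\end{proof}

In continuous time, we write $Q_{s,t}$ for the product, in chronological order, of the matrices $\Pi_i$ of the balls arriving in $(s,t]$. For $0\le x\le1/2$, define
\[
\gamma(x)=\int_0^x\frac{dy}{\lambda_{\lceil ny\rceil}},\qquad\text{so that}\qquad\frac x2\le\gamma(x)\le\frac x{\lambda_1}.
\]
On a vertex-transitive graph, $\frac1n\sum_{k\ge1}\lambda_k^{-1}$ is the variance of the free field at a vertex, and $\gamma(x)$ is the contribution of the slowest $xn$ modes.

Part (ii) of the next lemma plays the role of the accuracy condition of~\cite{FH}. The comparison with a static Dirichlet form over a window is in the spirit of~\cite{NOOT,MO}, and the use of all the eigenvalues follows the spectral profile method~\cite{GMT}.

\begin{lemma}[Decrease of the disagreement]\label{lem:decrease}
Let $[s,t]$ be a mixing window, $Q=Q_{s,t}$ and $g\in\R^\Omega$.
\begin{enumerate}[(i)]
\item $V(Qg)\le\big(1-\lambda_1/(48\tau)\big)V(g)$.
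\item If $G$ is vertex-transitive, $g\ge0$, $\bar g\le2/n$ and $V(g)\le1$, then
\[
V(g)\le768\,\tau\,\big[\gamma(V(g)/8)-\gamma(V(Qg)/8)\big].
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Apply the factors of $Q$ one at a time, and let $\Delta(\omega)$ be the sum of the squares of the successive changes of the entry $\omega$. By Pythagoras' theorem, $V(g)-V(Qg)=\frac1d\sum_\omega\Delta(\omega)$. Each entry changes at most $6\tau$ times. If $\omega$ and $\omega'$ contain a common vertex, both belong to some $\Omega_i$, and their entries are equal at that stage. By the Cauchy--Schwarz inequality,
\[
(g(\omega)-g(\omega'))^2\le12\tau\big(\Delta(\omega)+\Delta(\omega')\big).
\]
Let $f(v)$ be the mean of $g$ over the $2d$ requests containing $v$, and let $\cE$ be the sum over $v$ of the corresponding variances. Summing over the pairs $\omega,\omega'$ gives
\begin{equation}\label{eq:energy}
\cE\le12\tau\,\big(V(g)-V(Qg)\big).
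\end{equation}
We also have
\[
V(g)=\cE+\sum_v(f(v)-\bar f)^2,\qquad\ip f{f-Pf}=\frac1{2d}\sum_{(u,v)\in\Omega}(f(u)-f(v))^2\le2\cE,
\]
where the inequality is obtained by inserting $g(u,v)$ between $f(u)$ and $f(v)$. Hence $V(g)\le(1+2/\lambda_1)\cE\le4\cE/\lambda_1$, and~\eqref{eq:energy} gives (i).

For (ii), assume that $V(g)>0$ and let $k=\lceil nV(g)/8\rceil$. By transitivity, the orthogonal projection onto the eigenspaces with eigenvalue in $(0,\lambda_k)$ has constant diagonal, which is at most $(k-1)/n$. Since $f\ge0$ and $\sum_vf(v)\le2$, the projection of $f$ has squared Euclidean norm at most $4(k-1)/n\le V(g)/2$. Therefore $V(g)\le4\cE/\lambda_k+V(g)/2$, and
\[
V(g)\le96\tau\,\big(V(g)-V(Qg)\big)/\lambda_k.
\]
To conclude, note that the slope of $\gamma$ on $[0,V(g)/8]$ is at least $1/\lambda_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
\emph{Step 1: up to time $T$.} Lemma~\ref{lem:before}(i) with $x=n^{A+4}$ gives the bound on the gap for all $t\le T$, except with probability $3n^{-A-2}$.

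For the overload, let $\cA_t$ be the event that $\sigma>t$ and $|\bar h_r-r|\le1$ for all $r\le t$. Put $\tilde s_k(t)=\E[|S_k(t)|;\cA_t]/n$. For $t\le T$ we have $s_k(t)\le\tilde s_k(t)+\eps$, since $\cA_T$ fails with negligible probability. We claim that, for all integers $y\ge y_0$,
\begin{equation}\label{eq:envelope}
\tilde s_k(t)\le\alpha_y\,e^{-a(k-t-y)}\qquad\text{whenever $t\le T$ and $k\ge t+y$,}
\end{equation}
where
\[
\alpha_{y_0}=8e^{-a(y_0-1)},\qquad\alpha_{y+1}=a^{-1}(\alpha_y+2\eps)^{1/j}\alpha_y,
\]
and the constant $y_0\ge1$ is chosen so that $3\alpha_{y_0}/a^j\le1/e$.

The case $y=y_0$ follows from Lemma~\ref{lem:before}(i). Assume~\eqref{eq:envelope} for $y$, and let $k\ge t+y$ and $r\le t$. On $\cA_r$, the set $S=S_k(r)$ satisfies $P^j\1_S\le\alpha_y+2\eps$ everywhere. The $j$-th power of the restriction of $P$ to $S$ thus has row sums at most $\alpha_y+2\eps$. As this restriction is symmetric and nonnegative, $\ip{\1_S}{P\1_S}\le(\alpha_y+2\eps)^{1/j}|S|$. Every vertex of $S_{k+1}(t)$ has received a ball while its load was $k$. By~\eqref{eq:rate},
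\[
\tilde s_{k+1}(t)\le(\alpha_y+2\eps)^{1/j}\int_0^t\tilde s_k(r)\,dr\le\alpha_{y+1}e^{-a(k-t-y)},
\]
which proves the claim.

While $\alpha_y\ge\eps$, the numbers $x_y=3\alpha_y/a^j$ satisfy $x_{y+1}\le x_y^{1+1/j}$. So $\alpha_y\le\eps$ after at most $\lceil\log\log n/\log(1+1/j)\rceil$ steps. From then on, each step multiplies $\alpha_y$ by at most $\eps^{1/(2j)}$. Hence $\alpha_{y_1}\le n^{-A-4}$ for some
\[
y_1\le\frac{\log\log n}{\log(1+1/j)}+C\frac{\log n}{\log(1/\eps)}.
\]
Except with probability $3n^{-A-2}$, the event $\cA_T$ holds and $S_{t+y_1}(t)$ is empty for all integers $t\le T$. Since loads never decrease, we then have $\Over(h_t)\le y_1+2$ for all real $t\le T$.

Let $F(h)$ be the indicator that $h$ violates the bounds just obtained. It does not change when a constant is added to $h$. Put $u_m(h)=\E[F(H_m)|H_0=h]$ and $M=\lfloor nT/2\rfloor$. Except with negligible probability, $M+n$ balls arrive before time $T$. Therefore
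\begin{equation}\label{eq:short}
u_m(0)\le7n^{-A-2}\qquad\text{for }m\le M+n.
\end{equation}

\emph{Step 2: polynomially many balls.} Define $\nabla u_m(h)\in\R^\Omega$ by $\nabla u_m(h)(\omega)=u_m(h^\omega)-u_m(h)$. Its mean is $u_{m+1}(h)-u_m(h)$, and so
\begin{equation}\label{eq:onestep}
|u_m(h^\omega)-u_{m+1}(h)|^2\le d\,V(\nabla u_m(h)).
\end{equation}
By Lemma~\ref{lem:response}, for $H_0=h$ and $i\le m$,
\begin{equation}\label{eq:grad}
\nabla u_m(h)=\E\big[\Pi_1\cdots\Pi_i\,\nabla u_{m-i}(H_i)\big].
\end{equation}
Take $h\in\{0,1\}^I$, $m\ge M$ and $i=M$. Except with negligible probability, the first $M$ balls include all those of $[0,T/4]$, and the windows in this interval are mixing by Lemma~\ref{lem:windows}. By Lemma~\ref{lem:decrease}(i), the product in~\eqref{eq:grad} then multiplies the disagreement, which is at most $n$, by at most $e^{-c\lambda_1T/\tau^2}\le e^{-c\ell^2}$. As $V$ is convex, the right-hand side of~\eqref{eq:onestep} is negligible.

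Every vertex of minimum load owns a request. So a sequence of $n$ requests leads from $0$ to the all-ones vector through vectors in $\{0,1\}^I$. Using~\eqref{eq:onestep} along this sequence, we see that $|u_{m+n}(0)-u_m(0)|$ is negligible, uniformly in $m\ge M$. With~\eqref{eq:short}, this gives
\begin{equation}\label{eq:poly}
u_m(0)\le8n^{-A-2}\qquad\text{for }m\le m_1:=n^{2A+14}.
\end{equation}

\emph{Step 3: any number of balls.} Here we read the relation between variance and disagreement in the opposite direction, as in the lower bounds of~\cite{Oke}. Let $H_0=h$ be arbitrary. The martingale $u_{m+1-i}(H_i)$, $0\le i\le m+1$, takes values in $[0,1]$. Its increment at step $i+1$ has variance $\E V(\nabla u_{m-i}(H_i))/n$, which by~\eqref{eq:grad} is at least $V(\nabla u_m(h))/n$. Hence $V(\nabla u_m(h))\le n/(m+1)$, and~\eqref{eq:onestep} gives
\[
|u_m(h^\omega)-u_{m+1}(h)|\le n/\sqrt{m+1}.
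\]
If $\Gap(h)\le n^3$, some sequence of $N\le n^4$ requests leads from $h$ to a constant vector. By~\eqref{eq:poly},
\[
u_{m_1}(h)\le u_{m_1-N}(0)+2n^5/\sqrt{m_1}\le10n^{-A-2}.
\]
Finally, since $G$ is connected, Lemma~\ref{lem:pot} applies to every load vector with $\beta=n^{-2}$. For this choice of $\beta$ and $H_0=0$, we get $\E\Phi(H_m)\le4n$ for all $m$, because one step changes the expectation by $\E\cL\Phi/n$. Thus $\Prob(\Gap(H_m)>n^3)\le8ne^{-n/24}$. For $m>m_1$ we conclude that $u_m(0)=\E u_{m_1}(H_{m-m_1})\le n^{-A}$.
\end{proof}

\section{Applications and examples}\label{sec:appl}

We now verify the hypothesis of Theorem~\ref{th:main} for two classes of graphs, and then show that it cannot hold for all dense graphs. We begin with a lemma that turns a bound on the response into concentration. If $F$ is a function of the requests in $[0,T]$, we write $F^{s,\omega}$ for its value when an extra request $\omega$ is inserted at time $s$.

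\begin{lemma}[Concentration]\label{lem:conc}
Let $F$ be bounded. Suppose that there are random vectors $g_s\in[0,\ell^{-2}]^\Omega$, not necessarily adapted, such that
\[
\E\big[|F^{s,\omega}-F|\,\big|\,\cF_s\big]\le\E[g_s(\omega)|\cF_s]\qquad\text{for all $s$ and $\omega$,}
\]
and $\int_0^T\|g_s\|^2ds\le\ell^{-4}$ except with negligible probability. Then $|F-\E F|\le1$ except with negligible probability.
\end{lemma}
\begin{proof}
At a request $\omega$ arriving at time $s$, the martingale $\E[F|\cF_s]$ jumps by $\E[F^{s,\omega}-F|\cF_{s-}]$; see~\cite{LP}. Its jumps are thus at most $\ell^{-2}$, and its predictable quadratic variation is at most $\int_0^T\E[\|g_s\|^2|\cF_s]\,ds$. Split $\|g_s\|^2$ according to whether the exceptional event occurs. The exceptional part of the integral has negligible expectation, so it exceeds $\ell^{-2}$ with negligible probability. By the convexity inequality with $q=\ell^2$, the other part exceeds $e\ell^{-2}$ with probability at most $e^{-\ell^2}$. The claim follows from Freedman's inequality.
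\end{proof}

\subsection{Vertex-transitive graphs}

On a vertex-transitive graph, $P^j\1_{S_k(t)}(v)$ has expectation exactly $s_k(t)$, and only its fluctuations need to be controlled. Let $p_j=P^{2j}(v,v)$, and note that $\max(1/n,d^{-j})\le p_j\le1/d$.

\begin{theorem}[Transitive graphs]\label{th:trans}
Let $G$ be vertex-transitive, and suppose that $\gamma(p_j)\le\eps^4$ for some $\eps\le\ell^{-20}$. Then the hypotheses of Theorem~\ref{th:main} are satisfied, and~\eqref{eq:main} holds for every $m$.
\end{theorem}
\begin{proof}
We have $p_j\le2\eps^4$ and $T/n\le2\ell^{16}\gamma(1/n)\le2\ell^{16}\eps^4$, and~\eqref{eq:standing} follows. Call the multiples of $n^{-2}$ in $[0,T]$ \emph{grid times}. Let $\Lambda=4\ell^2/\eps$. For each triple $i=(v,k,t_i)$, where $1\le k\le n^2$ and $t_i$ is a grid time, put
\[
Y_i=\Lambda\big(P^j\1_{S_k(t_i)}(v)-s_k(t_i)\big),\qquad\text{so that }\E Y_i=0.
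\]

\emph{Step 1: the response of $Y_i$.} Let $\phi(\omega)=P^j(v,o_{h_{t_i}}(\omega))$. Define $g^i_s=\Lambda Q_{s,t_i}\phi$ for $s<t_i$, and $g^i_s=0$ otherwise. By Lemma~\ref{lem:response}, the conditional expectation of $|Y_i^{s,\omega}-Y_i|$, given $\cF_s$ and the load path, is at most $g_s^i(\omega)$. Moreover, both $|Y_i^{s,\omega}-Y_i|$ and $g^i_s(\omega)$ are at most $\Lambda\sqrt{p_j}\le\ell^{-10}$.

Since $r_h\le2$, we have $\bar\phi\le2/n$ and $V(\phi)\le2p_j\le1$. Suppose that all windows contained in $[0,t_i]$ are mixing. As $s$ decreases, $V(Q_{s,t_i}\phi)$ does not increase. Lemma~\ref{lem:decrease}(ii) bounds its values in each window by the decrease of $\gamma(V/8)$ over that window, and these decreases telescope. Adding the last, incomplete window and the contribution of the mean gives
\begin{equation}\label{eq:budget}
\int_0^T\|g_s^i\|^2ds\le\Lambda^2\Big(768\,\tau^2\gamma(p_j)+2\tau p_j+\frac{4T}n\Big)\le C\ell^{20}\eps^2\le\ell^{-10}.
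\end{equation}

\emph{Step 2: a truncated maximum.} Estimate~\eqref{eq:budget} needs mixing windows, which we only know to exist before $\sigma$. We therefore use a functional that has no response when $\sigma$ occurs early. For a grid time $t$, let
\[
Z_t=\sum_{i:\,t_i\le t}\cosh Y_i,\qquad F_t=\min(\log Z_t,\ell^2).
\]
We claim that
\begin{equation}\label{eq:implies}
\log Z_t\le\ell^2+1\quad\text{implies}\quad\sigma>t.
\end{equation}
Indeed, in this case $|Y_i|/\Lambda\le\eps/2$ whenever $t_i\le t$. Level sets grow with time, and $s_k$ changes by at most $n^{-2}$ between grid times. Levels $k>n^2$ are handled by monotonicity in $k$, since $s_{n^2}(T)\le T/n^2\le\eps/n$.

An extra request changes $\log Z_t$ by at most $1$, and so it can change $F_t$ only if $\log Z_t\le\ell^2+1$. For $|\delta|\le1$ we have $|\cosh(y+\delta)-\cosh y|\le2|\delta|\cosh y$. With $\pi_i=\cosh(Y_i)/Z_t$, it follows that
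\[
|F_t^{s,\omega}-F_t|\le6\cdot\1_{\{\log Z_t\le\ell^2+1\}}\sum_{i:\,t_i\le t}\pi_i\,|Y_i^{s,\omega}-Y_i|.
\]
The indicator and the weights are functions of the load path. So the first hypothesis of Lemma~\ref{lem:conc} holds for $F_t$, with
\[
g_s=6\cdot\1_{\{\log Z_t\le\ell^2+1\}}\sum_{i:\,t_i\le t}\pi_ig_s^i.
\]
Assume that $\Prob(\sigma>t)\ge1/2$. By~\eqref{eq:implies}, Lemma~\ref{lem:windows}, \eqref{eq:budget} and convexity, $\int\|g_s\|^2ds\le36\ell^{-10}$ except with negligible probability. Hence
\begin{equation}\label{eq:Fconc}
|F_t-\E F_t|\le1\quad\text{except with negligible probability.}
\end{equation}

\emph{Step 3: induction on time.} We prove that $\Prob(Z_t\le n^7)\ge0.9$ at every grid time. This is clear for $t=0$. Assume it for $t$, and let $t'=t+n^{-2}$. With probability at least $1-1/n$ no request arrives in $(t,t']$. In that case each new $Y_i$ differs from its counterpart at time $t$ by at most $\Lambda n^{-2}\le1$, and so $Z_{t'}\le4Z_t$. Thus $\Prob(Z_{t'}\le4n^7)\ge0.8$.

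By~\eqref{eq:implies}, we have $\Prob(\sigma>t')\ge1/2$, so~\eqref{eq:Fconc} holds at time $t'$. It follows that $F_{t'}\le\log(4n^7)+2<\ell^2$ except with negligible probability. By~\eqref{eq:implies} again, $\Prob(\sigma\le t')$ is negligible. Lemma~\ref{lem:windows} now shows that~\eqref{eq:budget} holds for all $i$ with $t_i\le t'$, except with negligible probability. By Lemma~\ref{lem:conc}, all these $Y_i$ then satisfy $|Y_i|\le1$ except with negligible probability, and in that case $Z_{t'}\le2n^3(n^2T+1)\le n^7$.

This completes the induction. Only the constant $0.9$ is carried from one grid time to the next, so the negligible bounds are uniform in $t'$. In particular, $\Prob(\sigma\le T)$ is negligible.
\end{proof}

Since $\gamma(p_1)\le1/(d\lambda_1)$, the theorem applies to every vertex-transitive graph with $d\lambda_1\ge\ell^{80}$. If $d\lambda_1$ is polynomial in $n$, it gives an overload of at most $\log_2\log n+O(1)$. The next two examples do not satisfy the condition $d\lambda_1\ge\ell^{80}$ in general.

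\begin{example}[Hypercube]
Let $G$ be the hypercube $\{0,1\}^d$, so that $d=\log_2n$.
\end{example}
Here $\lambda_1=2/d$ and $p_j\le(2j-1)!!\,d^{-j}$, so Theorem~\ref{th:trans} applies with $j=82$ and $\eps=\ell^{-20}$. For every $m$, with probability at least $1-n^{-A}$,
\[
\Gap(H_m)=O(\log n),\qquad\Over(H_m)=O(\log n/\log\log n).
\]
The bound of~\cite{PTW} is $O(\log^2n)$ for both quantities. As bounds valid for all $m$, both of our orders are optimal, by the lower bounds of~\cite{BF} and~\cite{KP} respectively.

\begin{example}[Geometric graphs]
Fix $D\ge1$. Let $I=(\Z/L\Z)^D$, and join two vertices if they are at distance at most $r$ in the supremum norm, where $3\le2r+1\le L$. Then $n=L^D$ and $d=(2r+1)^D-1$.
\end{example}
The eigenvalues of $P$ are expressed by products of Dirichlet kernels, and the frequency $\xi$ gives $\lambda\ge c_D\min(1,(r|\xi|/L)^2)$. Hence $\lambda_k\ge c_D\min(1,(kd/n)^{2/D})$, with a smaller constant. Summing over $k\le\lceil n/d\rceil$, we get
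\[
\gamma(p_1)=O(n/d^2)\quad\text{if }D=1,\qquad\gamma(p_1)=O(\ell/d)\quad\text{if }D\ge2.
\]
For $D\ge2$ and $d\ge\ell^{82}$, the gap is therefore $O(\log n)$ and the overload is $O(\log\log n+\log n/\log d)$. For fixed $\alpha>0$, the overload is at most $\log_2\log n+O(1)$ if $D\ge2$ and $d\ge n^\alpha$, or if $D=1$ and $d\ge n^{1/2+\alpha}$. By comparison, the bound of~\cite{PTW} is of order $(n/d)^{1/D}\log n$. In these examples the horizon $T$ can be much larger than $1/p_1$. It is essential that the main term of~\eqref{eq:budget} does not grow with $T$.

\subsection{Regular graphs without symmetry}

Without transitivity, the expected loads need not be equal. We control them by a comparison with independent copies of the mean-field process. Mean-field approximations of this type over bounded time intervals are known for queues on graphs~\cite{BMW}. Here monotonicity makes the error grow only linearly in time.

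\begin{theorem}[Moderate spectral gap]\label{th:regular}
Let $G$ be any connected $d$-regular graph, and suppose that $\lambda_1\sqrt d\ge\eps^{-2}$ for some $\eps\le\ell^{-20}$. Then the hypotheses of Theorem~\ref{th:main} are satisfied with $j=1$, and~\eqref{eq:main} holds for every $m$.
\end{theorem}
\begin{proof}
Conditions~\eqref{eq:standing} follow from $\lambda_1\le2$ and $T\le2\ell^{16}\eps^2\sqrt d$. Let $\kappa=\ell/\sqrt d$, so that $\kappa\le1$ and $4\kappa T\le\eps$. For each choice of sign, put $s^\pm_0=1$ and solve successively, for $k\ge0$,
\[
\dot s^\pm_{k+1}=(s^\pm_k-s^\pm_{k+1})\,(s^\pm_k+s^\pm_{k+1}\pm\kappa)_+,\qquad s^\pm_{k+1}(0)=0.
\]
Then $s^\pm_k(t)=\Prob(X^\pm_t\ge k)$ for the birth process $X^\pm$ that starts at $0$ and jumps from $k$ at rate $(s_k^\pm+s_{k+1}^\pm\pm\kappa)_+$. The right-hand side of the equation is nondecreasing in $s_k^\pm$, so induction on $k$ gives $s_k^-\le s_k^+$. Since $\sum_{k\ge0}(s^\pm_k-s^\pm_{k+1})(s^\pm_k+s^\pm_{k+1})=1$, we have $|\E X_t^\pm-t|\le\kappa t$. Therefore, for every $k$,
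\begin{equation}\label{eq:close}
0\le s_k^+(t)-s_k^-(t)\le\E X_t^+-\E X_t^-\le2\kappa t.
\end{equation}

Attach to each vertex an independent Poisson process of unit intensity on $[0,\infty)\times[0,3]$. We use these to construct $h_t$, together with copies $X_t^\pm(v)$ of $X^\pm_t$. At a point $(t,\theta)$ of the process at $v$, each of $h(v)$, $X^+(v)$ and $X^-(v)$ increases by one if $\theta$ is below its current rate. The pairs $(X^-(v),X^+(v))$ are independent across vertices.

Apply the Dvoretzky--Kiefer--Wolfowitz inequality, with $x=\kappa/4$, to the times at which the $d$ neighbors of $v$ reach level $k$. Take a union bound over $v$ and $k\le n^2$. Larger levels are covered by monotonicity, as $s^\pm_{n^2}(T)\le2T/n^2\le\kappa/4$. Outside an event of negligible probability, we obtain
\begin{equation}\label{eq:dkw}
\big|P\1_{\{X^\pm_t\ge k\}}(v)-s_k^\pm(t)\big|\le\kappa/2\qquad\text{for all $v$, $k$ and $t\le T$.}
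\end{equation}

When~\eqref{eq:dkw} holds, the rate of $X^+(v)$ is at least $r_{X^+}(v)$, and the rate of $X^-(v)$ is at most $r_{X^-}(v)$. Also, if $h\le X$ and $h(v)=X(v)$, then $r_h(v)\le r_X(v)$. By induction over the jumps, $X^-_t\le h_t\le X_t^+$ for all $t\le T$. Hence $P\1_{S_k(t)}(v)$ lies in the deterministic interval $[s_k^-(t)-\kappa/2,\ s_k^+(t)+\kappa/2]$, whose length is at most $3\kappa T$ by~\eqref{eq:close}. The number $s_k(t)$ is the expectation of the average of $P\1_{S_k(t)}$, so it is within a negligible distance of this interval. Since $4\kappa T\le\eps$, we conclude that $\Prob(\sigma\le T)$ is negligible.
\end{proof}

\begin{example}[Dense graphs]
Fix $\alpha>0$, and let $G$ be any regular graph with $\lambda_1\ge d^{-1/2+\alpha}$ and $d\ge\ell^{40/\alpha}$.
\end{example}
Taking $\eps=d^{-\alpha/2}$, we find that for every $m$, with probability at least $1-n^{-A}$,
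\[
\max_vH_m(v)\le\frac mn+\log_2\log n+O\Big(\frac{\log n}{\log d}\Big).
\]
This is the bound that~\cite{KP} gives for $m=n$, and it matches their lower bound in order. For polynomial degree the last term is $O(1)$, and we recover the bound proved in~\cite{BCSV} for the complete graph. Compared with~\cite{LS}, the leading constant is sharp, and the second eigenvalue of $P$ may tend to one instead of having to tend to zero.

\subsection{Graphs with a sparse cut}

Some assumption beyond the degree is necessary, as the following elementary example shows.

\begin{example}[Two cliques]
Let $1\le r\le d/4$. Take two copies of the complete graph on $d+1$ vertices, and delete $r$ disjoint edges from each. Match the $2r$ affected vertices of one copy with those of the other.
\end{example}
This graph is $d$-regular, and $\lambda_1$ is of order $r/d^2$. Among $m$ requests, the number that fall inside the first copy has mean $m/2-\Theta(mr/d^2)$ and standard deviation of order $\sqrt m$. For $m=\lceil d^4/r^2\rceil$, it exceeds $m/2$ by an amount of order $d^2/r$ with probability bounded away from zero. Under any strategy, the overload is then at least of order $d/r$, that is, of order $1/(d\lambda_1)$. So the hypothesis $\lambda_1\ge d^{-1/2+\alpha}$ cannot be weakened to $\lambda_1\ge d^{-1-\alpha}$.

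\section{Conclusion and perspectives}

We have shown that the bounds known for $n$ balls persist for arbitrarily many balls on large classes of graphs, including graphs with very poor expansion. The analysis rests on the averaging system that carries the effect of one extra ball. Its disagreement pays for the variance of the local load distributions, and its convergence allows us to pass from a finite horizon to all times.

Two limitations should be stressed. First, for regular graphs without symmetry we have not found the exact threshold. At polynomial degree, a doubly logarithmic overload is guaranteed if $\lambda_1\ge d^{-1/2+\alpha}$, and can fail if $\lambda_1$ is of order $d^{-1-\alpha}$. For vertex-transitive graphs $\lambda_1\ge d^{-1+\alpha}$ suffices, and we expect the same in general. A proof would need to exploit cancellations in the mean-field error, which Theorem~\ref{th:regular} ignores. Second, our hypotheses force the degree to be at least a positive power of $\log n$, since a few steps of the walk must already average over many vertices. Extending the method to bounded degree would require a different way of proving that neighboring loads cross frequently.

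\end{document}
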